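# The Tits alternative for graphical C(6) groups and systolic groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We use the terminology of Gruber [G1]. A graph Γ labelled by an alphabet S defines a group G(Γ), whose relations are the labels of closed paths. The condition C(n) says that the labelling is reduced and that no homotopically nontrivial closed path is a concatenation of fewer than n pieces. The weaker condition Gr(n) counts only *essential* pieces, which are paths with two occurrences not related by an automorphism of Γ.

The main theorem of [G1] says that a graphical C(7) group contains the free group F₂ unless it is trivial or infinite cyclic. We lower 7 to 6 and prove an alternative for every finitely generated subgroup.

**Theorem A.** Let Γ be a Gr(6)-labelled graph over any alphabet. Suppose that each component containing a cycle has only finitely many label-preserving automorphisms. Then every finitely generated subgroup of G(Γ) contains F₂ or is virtually ℤᵏ with k ≤ 2.

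The hypothesis holds for all C(6)-labelled graphs and for all Gr(6)-labelled graphs with finite components. In particular it holds for all classical C(6) presentations, finite or infinite. The constant 6 is optimal, since every finitely presented group embeds in a C(5) group [Go].

**Corollary B.** If Γ is C(6)-labelled over a finite alphabet, then G(Γ) contains F₂ unless it is trivial or infinite cyclic.

The method also applies to *systolic groups*, the groups acting properly and cocompactly on systolic complexes of any dimension [JS].

**Theorem C.** Every finitely generated subgroup of a systolic group contains F₂ or is virtually ℤᵏ with k ≤ 2.

**Corollary D.** Every torsion subgroup of a group as in Theorem A or Theorem C is finite.

### Previous results

Two results strengthen [G1] for the whole group. Gruber and Sisto [GS] proved that graphical C(7) groups, and Gr(7) groups with finite components, are virtually cyclic or acylindrically hyperbolic. Gruber [G2] proved that infinitely presented classical C(6) groups are SQ-universal. These results do not control arbitrary subgroups. We make no claim about acylindrical hyperbolicity.

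For subgroups, Osajda and Przytycki proved the Tits alternative for actions with uniformly bounded stabilisers on B(6) complexes, on two-dimensional systolic complexes [OP2], and on two-dimensional CAT(0) complexes [OP3]. Duda [Du] and Gui [Gu] deduced it for classical and graphical C(3)–T(6) groups.

Under C(6), Duda [Du] proved that torsion subgroups are finite in the classical case. Duda and Gui [DG] proved this in the graphical case under an additional hypothesis, and asked whether infinite torsion subgroups can exist without it. Corollary D answers their question in the negative. (They allow any base graph. Identifying its vertices makes their group a free factor of a group as in Theorem A.)

To my knowledge all four statements above are new, and Theorem A is new even for finite classical C(6) presentations.

### Method

Sections 2–5 prove a dichotomy for actions on bridged graphs: under a mild hypothesis, there is a free subgroup or a finite orbit at infinity. Section 6 deduces Theorem C. Sections 7–9 treat small cancellation groups, whose actions need not be proper.

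Several ideas come from elsewhere. The intersection graph of relators is due to Wise [Wi] and, in the graphical case, to Osajda and Prytuła [OPr]. The tree-like structure of layers appears in [OP1]. Lemma 5.1 adapts Furstenberg's stationary measure argument. Lemma 7.4 is modelled on the removal of free edges in [OP2]. The tree in Section 8 is built in the manner of Dunwoody's tracks.

## 2. Bridged graphs

For a metric d we use the following notation:

- the *interval* I(x,y) = {z : d(x,z)+d(z,y) = d(x,y)};
- its *layers* L_t(x,y) = {z ∈ I(x,y) : d(x,z) = t};
- its *width* w(x,y), the largest diameter of a layer;
- the Gromov product (x|y)_v = ½(d(v,x)+d(v,y)−d(x,y)).

A triple is *equilateral of size k* if each of its points is at distance k from every point of the interval between the other two. A *quasi-median* of (x₁,x₂,x₃) is an equilateral triple (y₁,y₂,y₃) such that

d(x_i,x_j) = d(x_i,y_i)+d(y_i,y_j)+d(y_j,x_j) for i ≠ j.

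If its size is 0, it is a *median*.

A connected simplicial graph W is *bridged* if its clique complex is simply connected and W has no induced cycle of length 4 or 5. These are the 1-skeleta of systolic complexes. We do not assume local finiteness. We use two standard facts ([Ch], [CCHO, Chapter 2]).

- **(B1)** Balls are convex. Hence layers are convex, and D(x,y) := L₁(x,y) is a clique.
- **(B2)** Every triple of vertices has a quasi-median.

A special case of (B2) is the *triangle condition*: two adjacent vertices equidistant from c have a common neighbour closer to c.

**Lemma 2.1.**

(a) For all v,x,y there is v′ ∈ I(v,y)∩I(x,y) with d(v,v′) ≤ 2(x|y)_v ≤ 2d(v,x).

(b) |w(x,y)−w(x′,y)| ≤ 4d(x,x′).

*Proof.* For (a), take the vertex corresponding to y in a quasi-median of (v,x,y).

For (b), put e = d(x,x′) and take two vertices in a layer of I(x,y). By (a), each can be moved at most 2e steps towards y into I(x′,y). Move one of them further towards y until they lie in the same layer. Each has then moved at most 2e. ∎

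**Lemma 2.2.** Let γ₀,…,γₙ be a geodesic. Let z₀,…,z_{n−1} be a path outside I = I(γ₀,γₙ), with z_i adjacent to γ_i and γ_{i+1}. Then w(γ₀,γₙ) ≤ 1.

*Proof.* A *flip* replaces γ_i by another common neighbour v of γ_{i−1} and γ_{i+1}. The z_j lie outside I, so the only possible chords of the pentagon γ_{i−1}, z_{i−1}, z_i, γ_{i+1}, v are vz_{i−1} and vz_i. Both are present, as there are no induced 4- or 5-cycles. So flips preserve the hypothesis, with the same z_j.

Any two geodesics with the same ends are related by flips. Indeed, their second vertices, if distinct, are adjacent and have a common neighbour u closer to the far end. By induction on length, both geodesics can be flipped so as to follow one fixed geodesic from u. They then differ by one flip.

Hence z_i is adjacent to every vertex of the i-th layer. This layer is convex and does not contain z_i, so it is a clique. ∎

**Lemma 2.3.**

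(a) If d(c,·) is constant on I(x,y), then w(x,y) ≤ 1.

(b) If z ∈ I(v,x) and w(v,z) ≥ 2, then D(v,x) = D(v,z).

(c) If d(x,x′) ≤ e and w(v,x) ≥ 4t+8e+2, then L_t(v,x) = L_t(v,x′).

*Proof.* (a) Take a geodesic (γ_i) from x to y, and common neighbours z_i of γ_i, γ_{i+1} closer to c. The z_i lie outside I(x,y), so consecutive ones are distinct. They are adjacent because D(γ_i,c) is a clique. Apply Lemma 2.2.

(b) Suppose z₀ ∈ D(v,x)∖I(v,z), and let (γ_i) be a geodesic from v to z. We construct z_i ∈ D(γ_i,x) inductively so that v,z₀,…,z_i is a geodesic. Such a z_i lies outside I(v,z), since z₀ does. It is therefore distinct from, and adjacent to, γ_{i+1} ∈ D(γ_i,x). Let z_{i+1} be a common neighbour of z_i and γ_{i+1} closer to x. Now Lemma 2.2 contradicts w(v,z) ≥ 2.

(c) Choose z ∈ I(v,x)∩I(v,x′) with d(x,z) ≤ 2e. For u ∈ I(v,z) with d(v,u) < t, Lemma 2.1(b) gives w(u,z) ≥ 2. So D(u,x) = D(u,z) = D(u,x′). Induct on the layer. ∎

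## 3. Geometry modulo bounded error

Fix a bridged graph W, a vertex o and a nonprincipal ultrafilter ω on ℕ. "Almost all" refers to ω. A sequence is *bounded* if some constant bounds almost all its terms.

Let Λ be the ordered vector space of real sequences modulo bounded sequences. Thus (tₙ) is positive in Λ exactly when tₙ → +∞ along ω. Let Ω be the set of sequences of vertices modulo bounded distance. It carries a Λ-valued metric d. All constant sequences give one point, again written o.

Suppose a group H acts on W. Every sequence g = (gₙ) in H acts isometrically on Ω. The group H itself, acting by constant sequences, fixes o.

Represent x, y and t, where 0 ≤ t ≤ d(x,y), by vertices xₙ, yₙ and integers 0 ≤ tₙ ≤ d(xₙ,yₙ). By Lemma 2.1(a), L_t(x,y) consists exactly of the points represented by sequences in L_{tₙ}(xₙ,yₙ). Consequently, in Ω:

- layers are nonempty and attain their diameters;
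- balls and layers are convex;
- quasi-medians exist and can be computed termwise;
- Lemma 2.1 holds.

Call I(x,y) *thin* if all its layers are single points, and *fat* otherwise. Thinness means that w(xₙ,yₙ) is bounded.

**Lemma 3.1.** The following hold in Ω.

(a) If d(c,·) is constant on I(a,b), then I(a,b) is thin, and (a,b,c′) is equilateral for some c′ ∈ I(c,a)∩I(c,b).

(b) Let (a,b,c) be equilateral of size k > 0, and let u ∈ I(a,b). Then (a,u,v) is equilateral for some v ∈ I(a,c)∩I(u,c). If u is the midpoint of a and b, then L_{k/2}(c,u) contains a point of I(c,a) and a different point of I(c,b). In that case I(c,u) is fat.

(c) The layer L_t(x,y) has diameter at most t. Intervals in it are thin, and triples in it have medians. It contains a point fixed by all its isometries.

(d) If 0 < t ≤ (x|y)_p, there are u ∈ L_t(p,x) and v ∈ L_t(p,y) with d(u,v) ≤ t.

*Proof.* (a) Take a termwise quasi-median (a′,b′,c′). As a′ ∈ I(a,b)∩I(a,c), constancy forces a′ = a. Likewise b′ = b. Lemma 2.3(a) gives w(a′ₙ,b′ₙ) ≤ 1.

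(b) Apply (a) to I(a,u) to obtain v. If u is the midpoint, apply it also to I(b,u), obtaining v′ ∈ I(b,c)∩I(u,c). Then v,v′ ∈ L_{k/2}(c,u). They differ because d(b,v) = k and d(b,v′) = k/2.

(c) The layer is convex and d(x,·) is constant on it. So (a) gives the diameter bound and thinness. A quasi-median of three points of the layer lies in the layer, and has size 0 by (b).

Let a,b realise the diameter δ, and let m be their unique midpoint. For z in the layer, the median of a,b,z lies, say, between a and m. Then d(z,m)+δ/2 ≤ d(z,b) ≤ δ. So m is the unique point of the layer within δ/2 of all its points.

(d) Let (p′,x′,y′) be a quasi-median of (p,x,y) of size k, and put r = d(p,p′). Then (x|y)_p = r+k/2. If t ≤ r, take u = v ∈ L_t(p,p′). Otherwise take u ∈ L_{t−r}(p′,x′) and apply (b). ∎

**Lemma 3.2.** Suppose a ∈ I(y,p), p ∈ I(a,x) and δ := (y|x)_p > 0.

(a) If 0 < t ≤ min(δ,d(a,p)), there is u ∈ L_t(p,y) with d(a,u) = d(a,p) and d(u,x) = d(p,x).

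(b) I(a,p) is thin.

*Proof.* (a) Take u ∈ L_t(p,y) and v ∈ L_t(p,x) with d(u,v) ≤ t. Then d(u,x) ≤ d(p,x). Since L_t(p,a) ⊆ L_t(p,y), the diameter bound gives d(a,u) ≤ d(a,p). Both inequalities are equalities because p ∈ I(a,x).

(b) Otherwise some layer of I(a,p) contains points b,b′ with 0 < t := d(b,b′) ≤ δ. By Lemma 3.1(a) there is p′ ∈ I(a,p) with b,b′ ∈ L_t(p′,a). The hypotheses hold with p′ in place of p, and with the same δ. So (a) gives u ∈ L_t(p′,y) with d(a,u) = d(a,p′).

The points u,b,b′ lie in L_t(p′,y), so they have a median m. As m ∈ L_t(p′,a), we have d(u,m) ≥ d(a,u)−d(a,m) = t. But d(u,b) and d(u,b′) are at most t. Hence b = m = b′, a contradiction. ∎

Call x,x′ *opposite* if o ∈ I(x,x′). In that case let M(x,x′) be the layer of I(x,x′) containing o. Call them *strictly opposite* if M(x,x′) = {o}.

**Proposition 3.3.** Let g₁,g₂,g₃ be sequences in H with g_i o ≠ o. Suppose the points g_i o are pairwise opposite, and so are the points g_i⁻¹o. Suppose also that either

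1. all three intervals I(o,g_i o) are fat, or
2. all these pairs are strictly opposite.

Then H contains F₂.

*Proof.* Let (a,b) be an ordered pair (g_i^σ o, g_j^σ o) with i ≠ j and σ = ±1. Choose ε > 0 in Λ with 2ε < d(o,a) for all such pairs. In case 1, require also 8ε < w(o,a). We claim that for z ∈ Ω,

(z|o)_a ≤ ε implies (z|b)_o = 0.

Choose a′ ∈ I(a,o)∩I(z,o) with d(a,a′) ≤ 2ε. Then a′ ≠ o and o ∈ I(a′,b). If (z|b)_o > 0, apply Lemma 3.2 to z,a′,o,b. In case 1, I(a′,o) is fat by Lemma 2.1(b), contradicting part (b). In case 2, part (a) gives a point of M(a,b) other than o. This proves the claim.

Represent ε by εₙ ≥ 0. Among vertices z with (z|o)_{aₙ} ≤ εₙ, choose zₙ maximising (z|bₙ)_o. By the claim these maxima are bounded, say by C for all pairs. Fix n for which these bounds hold, εₙ ≥ C, and all d(o,aₙ) > 2C. Write f_i ∈ H for the n-th term of g_i. For every vertex z, every i ≠ j and σ = ±1, we get

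(z|o)_{f_i^σ o} ≤ C implies (z|f_j^σ o)_o ≤ C.  (∗)

Consider a word f_{i₁} f_{i₂}⁻¹ f_{i₃} f_{i₄}⁻¹ ⋯ with consecutive indices distinct. Let v_j be the image of o under its prefix of length j. Translates of (∗) show inductively that (v₀|v_{j+1})_{v_j} ≤ C. Since d(v_j,v_{j+1}) > 2C, the distance d(v₀,v_j) strictly increases. So no nonempty such word is trivial, and f₁f₃⁻¹, f₂f₃⁻¹ freely generate F₂. ∎

## 4. Directions

Call a point x ≠ o of Ω *thin* if I(o,x) is thin. Two thin points have the same *direction* if their intervals from o share a point other than o. For a direction s represented by x, write s_t for the point of L_t(o,x). Different representatives give the same s_t for all small t > 0. We say that s *lies in* I(o,z) if s_t ∈ I(o,z) for small t > 0.

Let x,x′ be thin points with distinct directions s,s′. A quasi-median of (o,x,x′) has first point o. By Lemma 3.1(b), exactly one of the following holds:

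- x,x′ are opposite, and d(s_t,s′_t) = 2t for small t;
- (o,s_t,s′_t) is equilateral for small t.

In the second case call s,s′ *adjacent*. This defines a graph 𝒟 of directions, on which H acts.

**Lemma 4.1.**

(a) The directions lying in an interval I(o,z) form a clique.

(b) Two distinct nonadjacent directions have at most one common neighbour.

(c) Let x,x′ be opposite thin points with directions s,s′. Every u ∈ M(x,x′)∖{o} is thin, and its direction is a common neighbour of s,s′. Conversely, if a common neighbour exists, then I(x,x′) is fat.

(d) 𝒟 has no induced 5-cycle.

(e) If s,s′,s″ are pairwise adjacent, then for small t the three pairs among s_t,s′_t,s″_t have the same midpoint.

*Proof.* Throughout, t > 0 is small.

(a) This follows from the diameter bound in Lemma 3.1(c).

(b) Let m ≠ m′ be common neighbours of s,s′. The points o,m_t,m′_t lie in L_t(s_t,s′_t). Their median lies in I(o,m_t)∩I(o,m′_t) = {o}. So d(m_t,m′_t) = 2t, contradicting the diameter bound.

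(c) The interval I(o,u) lies in the layer M(x,x′), so it is thin. On it d(x,·) is constant, so the direction of u is neither equal nor opposite to s. The same holds for s′. Conversely, a common neighbour m gives m_t ∈ M(x,x′).

(d) An induced 5-cycle gives points a₁,…,a₅ with cyclically consecutive distances t and all other distances 2t. Let q be the midpoint of a₃,a₄, and r the midpoint of a₃,a₂. As a₃ ∈ I(a₂,a₄), we have d(q,r) = t.

Both a₂ and a₅ are within 3t/2 of q. By convexity, so is a₁ ∈ I(a₂,a₅). Hence q and r both lie in L_{t/2}(a₃,a₁), and d(q,r) ≤ t/2. This is a contradiction.

(e) Fix a small τ > 0. Let p be the midpoint of s_τ,s′_τ, and put c = s″_τ. By Lemma 3.1(b), I(o,p) is fat and s,s′ lie in it. By convexity, d(c,p) ≤ τ = d(c,o).

Let (o′,p′,c′) be a quasi-median of (o,p,c). If o′ = o, then d(c,p) = d(c,o)+d(p′,p), so p′ = p. Then I(o,p) is thin by Lemma 3.1(a), which is false. So o′ ≠ o, and s″ also lies in I(o,p).

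Thus s_t,s′_t,s″_t lie in one layer and have a median. Their mutual distances are t, so the median is a midpoint of each pair. These midpoints are unique because the intervals are thin. ∎

A *line* is a maximal clique of 𝒟 with at least two vertices. By (b), two adjacent directions belong to a unique line. Let ℐ be the bipartite incidence graph of directions and lines. Write ρ for its path metric, which may take the value ∞.

**Lemma 4.2.** The graph ℐ has no cycle of length less than 12. If H is finitely generated and has a finite orbit of vertices in ℐ, then it has a finite orbit in Ω∖{o}.

*Proof.* Suppose a shortest cycle contains n ≤ 5 directions. Uniqueness of lines excludes n = 2 and n = 3. A shortest cycle is isometrically embedded, so for n = 4 or 5 its directions form an induced cycle of 𝒟. This contradicts Lemma 4.1(b) or (d).

Let H₀ be the stabiliser of a vertex with finite orbit. It is finitely generated. If the vertex is a direction s, the generators of H₀ all fix s_t for small t. If it is a line, choose distinct s,s′ on it. By Lemma 4.1(e), any two pairs of directions on the line give the same midpoint for small t. So for small t the generators fix the midpoint of s_t,s′_t, which is at distance t from o. ∎

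## 5. A free subgroup or a finite orbit

**Lemma 5.1.** Suppose H is finitely generated and has no finite orbit of vertices in ℐ. For finite vertex sets P,Q there is h ∈ H with ρ(hP,Q) ≥ 3.

*Proof.* Let Σ be a finite symmetric generating set. Take the ω-limit of the Cesàro averages of the distributions of simple random walk on H. This is a finitely additive probability measure ν on H satisfying

ν(Y) = |Σ|⁻¹ ∑_{s∈Σ} ν(sY).

Fix a vertex p. Put Y_r(q) = {h : ρ(hp,q) = r} and φ_r(q) = ν(Y_r(q)). Since Y_r(sq) = sY_r(q), the value φ_r(q) is the average of the values φ_r(sq). We show successively that φ₀, φ₁, φ₂ vanish.

For q ≠ q′ the set Y_r(q)∩Y_r(q′) is null. For r = 0 it is empty. For r = 1,2, the girth bound puts all vertices at distance r from both q and q′ within r−1 of the midpoint of q,q′. So the earlier cases apply.

Therefore ∑_q φ_r(q) ≤ 1. If φ_r were nonzero, it would attain its maximum on a nonempty finite set. By the averaging property this set would be H-invariant, which is impossible.

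The set of h with ρ(hP,Q) ≤ 2 is thus a finite union of null sets. ∎

**Theorem 5.2.** Let a finitely generated group H act on a bridged graph. Suppose that go is a thin point for some sequence g in H. Then H contains F₂ or has a finite orbit in Ω∖{o}.

*Proof.* Assume there is no such finite orbit. By Lemma 4.2, Lemma 5.1 applies. Both x = go and y = g⁻¹o are thin. Let ξ and η be their directions.

Suppose first that each of the orbits Hξ and Hη contains three directions at pairwise ρ-distance greater than 4, say h_iξ and k_iη. By Lemma 4.1(c), case 2 of Proposition 3.3 applies to g_i = h_i g k_i⁻¹.

Replacing g by g⁻¹ if necessary, we may now assume that Hξ contains no such triple. Put

J = {h ∈ H : ρ(ξ,hξ) = 4}.

This set is closed under inversion. For h ∈ J, let ℓ(h) be the first line on the unique geodesic from ξ to hξ in ℐ.

**Claim 1.** For every finite set C of lines through ξ, there is h ∈ J with ℓ(h) ∉ C and ℓ(h⁻¹) ∉ C.

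Suppose not. By Lemma 5.1, choose h₁,h₂,… so that the sets h_i({ξ}∪C) are pairwise at distance at least 3. Put ξ_i = h_iξ. For i < j, either ρ(ξ_i,ξ_j) > 4, or the geodesic from ξ_i to ξ_j has length 4 and has its first line in h_iC or its last line in h_jC.

Apply Ramsey's theorem, renumber, and reverse the order if necessary. We obtain ξ₁,ξ₂,ξ₃ at pairwise distance 4, and c ∈ C, such that for i < j the geodesic from ξ_i to ξ_j starts with h_i c. Two of these three geodesics share an edge. Their union has at most 11 edges, so it is a tree. The three geodesics therefore have a common midpoint. It is adjacent to both h₁c and h₂c, contradicting ρ(h₁c,h₂c) ≥ 3.

**Claim 2.** Let z ∈ Ω be opposite to y. As h ranges over the elements of J for which z is not opposite to g⁻¹hx, the line ℓ(h) takes at most one value.

Take such an h. Applying g gives x ∈ I(gz,o) and x ∉ I(gz,hx). Hence o ∉ I(gz,hx). Also o ∈ I(x,hx). Lemma 3.2(a) gives a point u ≠ o in I(o,gz)∩M(x,hx). By Lemma 4.1(c), the common neighbour of ξ and hξ lies in I(o,gz). So does ξ. Therefore ℓ(h) is the unique line containing the clique of directions lying in I(o,gz). This line depends only on z, which proves the claim.

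By Lemma 5.1, choose k₁,k₂,k₃ ∈ H such that the points k_i y are pairwise opposite. Start with the sets Z_i = {k_i y}. For i = 1,2,3 in turn, we choose h_i ∈ J and replace Z_i by

{k_i g⁻¹ h_i x, k_i g⁻¹ h_i⁻¹ x},

keeping points of different sets opposite. This is possible. At step i, the other two sets contain finitely many points z, and each k_i⁻¹z is opposite to y. By Claim 2, it suffices that ℓ(h_i) and ℓ(h_i⁻¹) avoid a finite set. Claim 1 provides such an h_i.

Put g_i = k_i g⁻¹ h_i g k_i⁻¹. Then Z_i = {g_i o, g_i⁻¹o}. The interval I(o,g_i o) = k_i g⁻¹ I(x,h_i x) is fat by Lemma 4.1(c). Case 1 of Proposition 3.3 gives F₂ ≤ H. ∎

## 6. Proof of Theorem C

We use these published facts about a systolic group G.

- **(S1)** If the centraliser of a finite subset is infinite, it contains an element of infinite order. Indeed, G is biautomatic [JS], such centralisers are biautomatic [GeS], and an infinite automatic group is not a torsion group [Ep].
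- **(S2)** The centraliser of an element of infinite order is commensurable with Fₙ×ℤ for some n ≥ 0 [OPr, Theorem B].
- **(S3)** If a has infinite order and aᵐ is conjugate to aⁿ, then |m| = |n|. This holds in every biautomatic group [GeS].

Let G act properly and cocompactly on a locally finite bridged graph W. Let H ≤ G be finitely generated, not virtually cyclic, and without F₂. By Stallings' theorem, H is one-ended.

*We show that H has a finite orbit in Ω∖{o}.* By Theorem 5.2, we may assume that no sequence g in H makes go thin. By properness, w(o,ho) → ∞ as h leaves finite subsets of H.

Fix n. By Lemma 2.3(c), the set Lₙ(o,ho) does not change along edges of the Cayley graph of H outside a finite set. As H is one-ended, it is the same for all but finitely many h. So we can choose gₙ with

Lₙ(o,gₙo) = Lₙ(o,sgₙo) ≠ ∅ for every generator s of H.

Put x = (gₙo) ∈ Ω and t = (n) ∈ Λ. Then sL_t(o,x) = L_t(o,sx) = L_t(o,x). By Lemma 3.1(c), H fixes a point of this layer, and that point is not o.

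Thus a finite-index subgroup H₀ fixes a point p ≠ o. By cocompactness, p = (γₙo) with γₙ ∈ G. Let s₁,…,s_r generate H₀. The distances d(o,γₙ⁻¹s_jγₙo) are bounded. So on a set of almost all n, the tuples (γₙ⁻¹s_jγₙ)_j take finitely many values. On this set the γₙ take infinitely many values, since p ≠ o. Whenever the tuples for m and n agree, γₙγₘ⁻¹ centralises H₀.

Hence H₀ has infinite centraliser. By (S1) and (S2), a finite-index subgroup of H embeds in Fₙ×ℤ. Its projection to Fₙ is cyclic, since H contains no F₂. So H is virtually ℤᵏ with k ≤ 2. ∎

## 7. The graph of relators

Let Γ be as in Theorem A, let G = G(Γ), and let X be its Cayley graph. Discard the components of Γ that are trees. Then add a separate edge for each letter that no longer occurs. This changes neither G nor the Gr(6) condition, and now every component has a finite automorphism group.

We use three facts from [G1]. Their proofs do not use finiteness of the alphabet.

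- **(G1)** Every label-preserving map from a component of Γ to X is injective (Lemma 4.1).
- **(G2)** Consider diagrams whose faces are labelled by homotopically nontrivial closed paths in Γ. In a minimal such diagram for a word, the faces are simply connected, there are no interior spurs, and interior arcs are essential pieces (Corollary 2.11). Minimal means least area, and then fewest edges.
- **(G3)** If all faces of a disc diagram have at least 6 edges and all interior vertices have degree at least 3, then ∑(5/2 − deg v) ≥ 3, summed over boundary vertices (Lyndon's formula, Theorem 2.6).

A *relator* is the image in X of a component of Γ under a label-preserving map. Relators cover X and have finite stabilisers in G. Their loops normally generate π₁X.

A path contained in two distinct relators is an essential piece. Otherwise the two embeddings would agree up to an automorphism and would have the same image. Hence:

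**(†)** A closed path in a relator R is null-homotopic in R if it is a concatenation of at most five paths, each contained in a relator other than R.

Let W be the graph whose vertices are the relators, with two adjacent when they intersect. The next two statements are essentially in [OPr]. We include proofs because our components may be infinite.

**Lemma 7.1.** Let n ≤ 5, let R₁,…,Rₙ be relators, and let x_i ∈ R_i∩R_{i+1} be vertices, with indices modulo n. There are paths γ_i in R_i from x_{i−1} to x_i whose concatenation is null-homotopic in the graph X.

*Proof.* Choose the γ_i so that a minimal diagram for their concatenation has least possible area. No face with an edge on γ_i maps into R_i, since otherwise we could push γ_i across it.

Suppose there is a face, and consider a disc component of the diagram. At most five marked vertices divide its boundary into paths, each made of edges of a single γ_i. Forget the unmarked vertices of degree 2. Every resulting edge is an essential piece, so every face has at least six edges. At most five boundary vertices have degree 2, which contradicts (G3). So the diagram is a tree. ∎

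**Corollary 7.2.** Two adjacent relators intersect in a tree. Three pairwise adjacent relators have a common vertex. The graph W is bridged.

*Proof.* Lift the closed path of Lemma 7.1 to the universal covering tree of X. For n = 2, both lifted paths contain the segment between their common ends. So R₁∩R₂ is connected, and it is a tree by (†). For n = 3, the three lifted paths have a common vertex. For n = 4 or 5, two nonconsecutive paths meet, because intersection graphs of subtrees of a tree are chordal. So W has no induced 4- or 5-cycle.

Relators are connected, so the usual map from X to the nerve of this cover is surjective on π₁. It kills all loops in relators. Thus the nerve is simply connected, and so is the clique complex of W. ∎

The *link* of R is the subgraph of W induced on the neighbours of R. For a family 𝒩 of relators put

R[𝒩] = ⋃ {R∩N : N ∈ 𝒩, N ≠ R}.

**Lemma 7.3.** Let R₀ be adjacent to R, and let 𝒩 be the ball of radius 2 about R₀ in the link of R. Then R[𝒩] is a forest. Moreover, if R₀ ∈ D(R,q), then 𝒩 contains every neighbour N of R with d(q,N) ≤ d(q,R).

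*Proof.* Fix a vertex x₀ ∈ R∩R₀. For each N ∈ 𝒩, choose N′ in the link that is equal or adjacent to both R₀ and N. By Corollary 7.2, we can reach any point of R∩N from x₀ by travelling successively in R∩R₀, R∩N′ and R∩N.

Two such paths with the same endpoint form a closed path with five parts, after merging the two parts in R∩R₀. By (†) they are homotopic. So the inclusion R[𝒩] → R lifts to the universal covering tree of R, and R[𝒩] is a forest.

For the last assertion, N belongs to the clique D(R,q) or, by the triangle condition, is adjacent to a member of it. ∎

For K ≤ G, call a family of relators *K-finite* if it is a union of finitely many K-orbits. Call a nonempty K-finite family 𝒜 *essential* if R[𝒜] contains a cycle for every R ∈ 𝒜.

**Lemma 7.4.** Let K ≤ G be finitely generated, with no essential family. Then K is a free product of finitely many groups, each infinite cyclic or contained in the stabiliser of a relator.

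*Proof.* Put Θ = X/K, so that K = π₁Θ/π₁X. For a K-finite family 𝒜, let K_𝒜 be the quotient of π₁Θ by the loops in members of 𝒜.

Since there is no essential family, we can order orbit representatives R₁,…,Rₘ of 𝒜 so that each

Φ_i = R_i[KR_i ∪ ⋯ ∪ KRₘ]

is a forest. The finite group A_i = Stab_K(R_i) acts freely and without inversions on Φ_i. So Φ_i/A_i is a forest. Extend it to a spanning tree of R_i/A_i, and let E_i be the set of remaining edges.

By the definition of Φ_i, the image in Θ of an edge of E_i is not the image of any other edge of R_j/A_j with j ≥ i. Let Θ_i be Θ with the images of E₁,…,E_i deleted. Then Θ_{i−1} is obtained by gluing R_i/A_i to Θ_i along the spanning tree. By van Kampen's theorem, π₁Θ is the free product of the groups π₁(R_i/A_i) and π₁Θₘ. Hence

K_𝒜 ≅ A₁ ∗ ⋯ ∗ Aₘ ∗ π₁Θₘ.

In particular, finite subgroups of K_𝒜 inject into stabilisers of relators in K.

Fix lifts to π₁Θ of r generators of K, and let B_𝒜 ≤ K_𝒜 be the subgroup they generate. By the theorems of Kurosh and Grushko, B_𝒜 is a free product of j ≤ r finite or infinite cyclic groups. Its Euler characteristic is 1−j plus a sum of at most r unit fractions. Such numbers admit no infinite strictly increasing sequence. So we can choose 𝒜 maximising χ(B_𝒜).

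For a K-finite 𝒜′ ⊇ 𝒜, the surjection B_𝒜 → B_𝒜′ is injective on finite subgroups. Let F′ be a free subgroup of finite index in B_𝒜′. Its preimage F is torsion-free, hence free, and has the same index. Maximality gives rank F ≤ rank F′. So F → F′ is an isomorphism, and therefore B_𝒜 → B_𝒜′ is too.

Every element of the kernel of B_𝒜 → K dies in some B_𝒜′. Hence K ≅ B_𝒜. ∎

From now on Ω is built from this graph W, with any base relator o.

**Lemma 7.5.** If K has an essential family, then go is a thin point for some sequence g in K.

*Proof.* Start with adjacent members R₀,R₁ of the family. By Lemma 7.3, we can successively choose a neighbour R_{i+1} of R_i in the family, at distance at least 3 from R_{i−1} in the link of R_i.

We show inductively that d(R₀,R_i) = i and D(R_i,R₀) = {R_{i−1}}. If d(R₀,R_{i+1}) ≤ i, then R_{i+1} is equal or adjacent to R_{i−1}, by the triangle condition. This is excluded. Any N ≠ R_i in D(R_{i+1},R₀) is adjacent to R_i, and hence to R_{i−1} by the triangle condition. This is also excluded.

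So I(R₀,Rₙ) is a path of length n, and (Rₙ) is a thin point. It has the form go because the family is K-finite. ∎

**Lemma 7.6.** Every locally finite subgroup of G is finite.

*Proof.* A finite family is never essential: apply Lemma 7.3 to a member farthest from o. By Lemma 7.4, every finite subgroup therefore fixes a relator.

Suppose an element k of finite order fixes distinct relators R,R′. It preserves R[D(R,R′)], which is a tree by Corollary 7.2 and Lemma 7.3. So k fixes a vertex of X, and k = 1.

Thus a nontrivial element k of a locally finite subgroup fixes a unique relator. Every finite subgroup containing k fixes that relator. So the whole subgroup fixes it and is finite. ∎

## 8. Proof of Theorem A

Let H ≤ G be finitely generated and without F₂. If H has no essential family, it is virtually free by Lemma 7.4, and hence virtually cyclic. Otherwise Lemma 7.5 and Theorem 5.2 apply. After passing to a subgroup of finite index, we may assume that H fixes a point p ≠ o of Ω.

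For each sequence q = (qₙ) representing p, define

b_q(R) = lim_ω (d(qₙ,R) − d(qₙ,o)).

Let 𝔅 be the set of these functions. They are integer-valued and 1-Lipschitz on W. The group H permutes them up to additive constants.

Let U(R) be the set of neighbours N of R such that b(N) ≤ b(R) for at least one b ∈ 𝔅.

**Step 1: R[U(R)] is a forest.**

A cycle would involve finitely many N₁,…,N_r ∈ U(R), witnessed by sequences q¹,…,qʳ. These sequences are at bounded distance from one another. Repeated use of Lemma 2.1(a) gives zₙ ∈ ⋂_j I(R,qʲₙ) at bounded distance from q¹ₙ.

For almost all n we have zₙ ≠ R, and d(qʲₙ,N_j) ≤ d(qʲₙ,R) for every j. Fix such an n and take R₀ ∈ D(R,zₙ). Then R₀ ∈ D(R,qʲₙ) for every j, so Lemma 7.3 excludes the cycle.

Call an edge NN′ of W *rigid* if b(N)−b(N′) is independent of b ∈ 𝔅, and *slack* otherwise. Let T ⊆ X be the union of the trees N∩N′ over all slack edges. It is H-invariant.

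**Step 2: T is a forest.**

Suppose c is a simple cycle in T, viewed as a 1-cycle modulo 2. Write c = ∑_{R∈ℱ} c_R, where ℱ is a finite set of relators and c_R is a nonzero cycle in R. Choose R ∈ ℱ maximising some fixed function in 𝔅.

Consider an edge of c_R. If it lies in another member of ℱ, that member belongs to U(R). Otherwise it lies in c, and hence in N∩N′ for a slack edge NN′. Then one of b(N)−b(R) and b(N′)−b(R), say the first, depends on b. This integer is at most 1, so it is at most 0 for some b. Thus N ∈ U(R).

So c_R is supported in R[U(R)], contradicting Step 1.

**Step 3: an action on a tree.**

A *rigid class* is a component of W after deleting the slack edges. Form a bipartite simplicial graph 𝒯 whose vertices are the rigid classes and the components of T. Join a class V to a component T₀ if some member of V meets T₀.

Define a map W → 𝒯 as follows. Send each relator to its class, and collapse the rigid edges. Send a slack edge NN′ to the path of length two through the component containing N∩N′.

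The three relators of a triangle of W have a common vertex. So all slack edges of the triangle give the same component of T, and the triangle maps to a null-homotopic loop. As the clique complex of W is simply connected, every loop in W has null-homotopic image.

Conversely, consider a path V,T₀,V′ in 𝒯. Join a member of V to a member of V′ by a path in T₀, and cover its successive edges by relators. This gives a path in W whose image joins V to V′ within the star of T₀. Rigid classes are connected, so every loop in 𝒯 is homotopic to the image of a loop in W. Also 𝒯 is connected. Hence 𝒯 is a tree, on which H acts without inversions.

**Step 4: after passing to finite index, H has a torsion-free locally cyclic normal subgroup Q with cyclic quotient.**

The stabiliser of a component of T acts freely on that tree. It is therefore free, and so trivial or infinite cyclic. The same then holds for edge stabilisers of 𝒯.

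A group without F₂ acting on a tree without inversions fixes a vertex, fixes an end, or preserves a line. Passing to a subgroup of index at most two, we may assume that H fixes a vertex or an end.

If H fixes an end, let Q be the kernel of the translation homomorphism H → ℤ. Each finite subset of Q fixes an edge, so Q is torsion-free and locally cyclic. If H fixes a component of T, then H is cyclic.

Suppose H fixes a rigid class V. On V all functions in 𝔅 agree up to constants. So β(h) = b(hR)−b(R) is independent of R ∈ V and b ∈ 𝔅, and defines a homomorphism H → ℤ.

Let K ≤ ker β be finitely generated. The function b is constant on a K-orbit, so it is bounded on every K-finite family. Applying Step 1 to a member maximising b shows that no such family is essential. By Lemma 7.4 and the absence of F₂, the group K is finite, infinite cyclic or infinite dihedral.

If ker β is a torsion group, it is finite by Lemma 7.6, and we put Q = 1. Otherwise its elements of infinite order, together with 1, form a locally cyclic characteristic subgroup Q of index at most two. In either case H/Q is virtually cyclic. Passing to finite index completes the step.

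**Step 5: conclusion.**

Write H = Q⟨t⟩. We may assume that there is a ∈ Q∖{1}. Since Q embeds in ℚ, there is a relation taᵐt⁻¹ = aⁿ with m,n ≠ 0.

Represent a and t by words. The relation follows from finitely many closed paths of Γ, which we may take in pairwise nonisomorphic components. In each of these components, choose a finite connected subgraph that contains the relevant paths and is invariant under the component's finite automorphism group. Let Γ′ be their union. Every essential piece of Γ′ is an essential piece of Γ, so Γ′ satisfies Gr(6).

Regard Γ′ as labelled by a finite alphabet containing the letters of a and t. The group G(Γ′) acts properly and cocompactly on its locally finite graph of relators. By Corollary 7.2 it is systolic. The relation holds in G(Γ′), and a has infinite order there. So |m| = |n| by (S3).

Consequently t² commutes with aᵐ. An automorphism of a subgroup of ℚ that fixes a nonzero element is the identity, so t² centralises Q. Thus Q⟨t²⟩ is an abelian subgroup of finite index in H. It is finitely generated, of rank at most 2. ∎

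## 9. The corollaries

**Proof of Corollary D.** By Theorems A and C, a torsion subgroup is locally finite. In the setting of Theorem A, apply Lemma 7.6. In a systolic group, every finite subgroup stabilises a simplex [CO]. So finite subgroups have bounded order, and locally finite subgroups are finite. ∎

**Proof of Corollary B.** The group G is finitely generated, and it is torsion-free by [G1, Theorem 2.18]. By Theorem A, it remains to exclude ℤ² and the Klein bottle group. We refine the argument of [G1, Remark 3.3].

If an edge on a simple cycle is not a piece, its letter occurs only once. Deleting the edge and the letter is a Tietze transformation that preserves C(6). So we may assume that every edge on a simple cycle is a piece. Then simple cycles of Γ have length at least 6.

In either group, any generating alphabet contains distinct letters a,t with a² central. So a²ta⁻²t⁻¹ labels a closed path without backtracking in X. This path contains a simple closed subpath c of length at most 6.

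By [G1, Lemma 2.13], c bounds a disc diagram whose faces are labelled by simple cycles of Γ and whose interior arcs are pieces. Suppose it has at least two faces. Write i(f) ≥ 1 for the number of interior arcs of a boundary face f. Lyndon's formula [G1, Theorem 2.5] gives ∑(4−i(f)) ≥ 6, summed over boundary faces. So at least two of them have i(f) ≤ 3. Each has at least 6−i(f) exterior edges, and hence

|c| ≥ ∑_{i(f)≤3} (2 + (4−i(f))) ≥ 10.

This is impossible, so there is only one face. Then |c| = 6, and a²ta⁻²t⁻¹ labels a simple cycle of Γ. Both a² and t occur in two places on this cycle. It is therefore a concatenation of four pieces, contradicting C(6). ∎
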